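\documentclass[reqno,11pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bJ}{{\mathbf J}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\sgn}{{\rm sgn}\,}

\begin{document}

\title{\bf Cubic life span\\ of periodic gravity water waves in finite depth}
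\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study two-dimensional, space periodic, irrotational water waves over a flat bottom, with gravity and without surface tension. For \emph{every} depth, we show that solutions with smooth Sobolev data of size $\e$ keep this size for times of order $\e^{-3}$. This time scale was known in deep water, where the quartic Birkhoff normal form is integrable. In finite depth non-trivial $4$-waves resonances can occur, and there are always exponentially small divisors. We prove that these resonances are finitely many, and that each exponentially small divisor comes with an equally small interaction coefficient. For almost every depth the life span is longer by a power of $|\log\e|$ which grows with the regularity.
\end{abstract}

\section{Introduction and main results}

Let an ideal irrotational fluid fill the region $\{x\in\T,\ -h<y<\eta(t,x)\}$, where $\T:=\R/2\pi\Z$ and $0<h<\infty$. Gravity is normalized to $1$ and there is no surface tension. The velocity potential $\Phi$ is harmonic and periodic, with $\Phi_y=0$ on the bottom. Call $\psi$ its trace on the free surface and $G(\eta)\psi:=(\Phi_y-\eta_x\Phi_x)|_{y=\eta}$ the Dirichlet-Neumann operator. The components of the velocity at the surface are
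\[
B:=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2}\,,\qquad V:=\psi_x-B\eta_x\,,
\]
and the motion is governed by the Zakharov-Craig-Sulem system \cite{Za,CrSu}
\be\label{WW}
\pa_t\eta=G(\eta)\psi\,,\qquad \pa_t\psi=-\eta-\tfrac12\psi_x^2+\tfrac12(1+\eta_x^2)B^2\,.
\ee
It is Hamiltonian, with $H=\frac12\int_\T(\psi G(\eta)\psi+\eta^2)\,dx$. We take $\eta$ and $\psi$ with zero average, read the second equation modulo constants, and write \eqref{WW} as $\pa_tW=X(W)$, with $W:=(\eta,\psi)$. The linear frequencies are
\[
\Om_j:=\Om(j):=\sqrt{j\tanh(hj)}\,,\qquad j\in\Z\setminus\{0\}\,.
\]

Denote by $\|\cdot\|_s$ the norm of $H^s(\T)$, and by $X^s$ the set of $W$ for which
\[
\|W\|_{X^s}:=\|\eta\|_{s+\frac12}+\|\psi\|_{s+\frac12}+\|V\|_s+\|B\|_s
\]
is finite. We use the local theory of Alazard-Burq-Zuily \cite[Theorem 2.3]{ABZ2}, which includes periodic data. Let $s>3/2$, and take a datum in $X^s$ such that $\eta+h$ and the Taylor coefficient are bounded below by a positive constant, as they are for small data. Then \eqref{WW} has a unique solution which is bounded in $X^s$ and continuous in $X^{s'}$ for all $s'<s$, on a time interval depending only on these lower bounds and on the norm of the datum. By a \emph{solution} we always mean one in this class.

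In infinite depth, Berti-Feola-Pusateri \cite{BFP} proved that small solutions exist for times of order $\e^{-3}$. Their theorem rests on a cancellation found by Dyachenko-Zakharov \cite{DZ} and Craig-Worfolk \cite{CW}: for $\Om_j=\sqrt{|j|}$, all non-trivial resonant $4$-waves interactions have zero coefficient. In finite depth the longest time known for all small data is, to our knowledge, $\e^{-2}$; see \cite{HGIT} and the survey \cite{Be}. Two obstacles appear at the next order. Some depths carry non-trivial $4$-waves resonances to which the cancellation does not apply. Moreover, at every depth, the deep water resonances turn into exponentially small divisors, which no fixed gain of derivatives can absorb (Remark \ref{rem:res}). The purpose of this paper is to reach the time $\e^{-3}$ at all depths.
\\[1mm]
{\it Main results.} The first result is an energy inequality with no loss of derivatives. In the three statements $s_0$ is an absolute constant.

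\begin{theorem}{\bf (Quintic energy estimate)}\label{thm:E}
Let $h_0>0$ and $s\ge s_0$. There are $\bar\e,C>0$ such that, for every $h\in[h_0,\infty)$, there is a real functional $\cE$ on $\{W\in X^s:\|W\|_s\le\bar\e\}$ with
\[
C^{-1}\|W\|_{X^s}^2\le\cE(W)\le C\|W\|_{X^s}^2\,,
\]
and every solution which lies in this set for $t\in[0,T]$ satisfies
\be\label{quintic}
|\cE(W(T))-\cE(W(0))|\le C\int_0^T\|W(t)\|_s^3\,\|W(t)\|_{X^s}^2\,dt\,.
\ee
\end{theorem}

\begin{theorem}{\bf (Cubic life span)}\label{thm:main}
Let $h_0>0$ and $s\ge s_0$. There are $\e_0,c,C>0$ such that, for {\rm every} $h\in[h_0,\infty)$, every $\e\le\e_0$ and every datum with $\|W(0)\|_{X^s}\le\e$, the solution of \eqref{WW} exists on $[-T_\e,T_\e]$ with $T_\e=c\,\e^{-3}$, and
\be\label{bound}
\sup_{|t|\le T_\e}\|W(t)\|_{X^s}\le C\e\,.
\ee
\end{theorem}

For most depths one can go beyond the scale $\e^{-3}$.

\begin{theorem}{\bf (Generic depths)}\label{thm:gen}
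Let $s\ge s_0$. With constants depending on $h$ and $s$, the conclusion of Theorem \ref{thm:main} holds

$(i)$ with times $T_\e$ such that $\e^3T_\e\to\infty$ as $\e\to0$, for all $h$ outside a countable set;

$(ii)$ with $T_\e=\e^{-3}|\log\e|^{(s-s_0)/3}$, for almost every $h>0$.
\end{theorem}

We do not compute $s_0$, and we make no claim about the optimality of these times. The proofs are organized around the following points.

\smallskip
1. Apart from finitely many quartets, a non-trivial $4$-waves divisor is either bounded below by a power of the largest wave number, or it comes from a deep water resonance. In the second case it is at least $ce^{-2hn}$, where $n$ is the smallest wave number of the quartet (Lemma \ref{lem:4}).

2. On a quartet of the second kind, every intermediate wave number in the quartic normal form has modulus at least $n$. The coefficient is therefore $e^{-2hn}$-close, up to polynomial factors, to its deep water value, which is zero. The two exponentials cancel in the quotient.

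3. The remaining quartets involve finitely many modes. On these modes we replace the Sobolev weight by $\Om_j$. This use of the quadratic Hamiltonian is due to Berti-Feola-Franzoi \cite{BFF}, who applied it to the $3$-waves resonances of gravity-capillary waves.

4. The energy is built in non-symplectic variables, in which no derivative is lost. The information of points 2 and 3 is carried over to them by a normal form identification, as in \cite{BFP}. We need a quantitative form of it, valid off the resonant set (Proposition \ref{prop:id}). The only other cancellation we need follows from time reversibility.

\smallskip
\noindent{\it Literature.} For the local Cauchy problem, which gives the time $\e^{-1}$, we refer to \cite{La,ABZ1,ABZ2}.
\\[1mm]
{\it Deep water.} The time $\e^{-2}$ follows from the energy estimates in \cite{Wu1,IP,AD,HIT}. After \cite{BFP}, quintic energy estimates were obtained by Wu \cite{Wu2}, Zheng \cite{Zh} and Deng-Ionescu-Pusateri \cite{DIP}. Recently He-Xiao-Cao \cite{HXC} reached $\e^{-5}$ for data satisfying a non-resonance condition. All these works assume $h=\infty$.
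\\[1mm]
{\it Finite depth.} Harrop-Griffiths, Ifrim and Tataru \cite{HGIT} obtained the time $\e^{-2}$, working on the line. Quasi-periodic standing waves were constructed for most depths in \cite{BBHM}. With surface tension, the time $\e^{-2}$ holds for all values of the parameters \cite{BFF}, and $\e^{-N}$ for almost all of them \cite{BD,BMM}.
\\[1mm]
{\it Methods.} The good unknown and the symmetrizer come from \cite{AM,ABZ1}. Our classes of multilinear forms are in the spirit of Delort-Szeftel \cite{DS} and Delort \cite{De}; see \cite{HIT} for modified energies. Reading Taylor coefficients off the linearized equation, and pairing the two transport terms, are devices which also appear in \cite{HXC}.

\section{Functional setting}

Until Section \ref{sec:gen} all constants are uniform in $h\ge h_0$. The letter $\nu$ denotes an exponent which may increase from line to line and \emph{never depends on $s$}. The constants $c,C$, and those implicit in $\lesssim$, may depend on $s$ and $h_0$. We write $f=\sum f_je^{\ii jx}$.

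\begin{definition}{\bf (Regular series and operators)}
Consider power series in the complexified variable $W$ which commute with translations. A function valued series is \emph{regular} if, for each $\ell$, it defines a bounded holomorphic map from a ball centered at $0$ in some $H^{\nu(\ell)}$ to $H^\ell$. An operator valued series has \emph{order $d$} if the same holds with values in $\mathcal L(H^{\ell'},H^{\ell'-d})$ for all $|\ell'|\le\ell$. It is \emph{smoothing} if it has every order. We write $A\equiv A'$ when $A-A'$ is smoothing.
\end{definition}

Multiplication by a regular function has order $0$, and orders add under composition. These notions are preserved if we differentiate along a regular vector field, or replace $W$ by a regular series without constant term. By the Cauchy estimates and polarization, the Taylor term of degree $p\geq1$ of a bounded holomorphic map on a ball is a symmetric $p$-linear map of norm at most $C^p$.

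\begin{lemma}\label{lem:tame}
Let $Y$ be regular, with $Y(0)=0$ and $dY$ of order $0$. Then $Y$ is holomorphic from a neighborhood of $0$ in $H^\ell$ to $H^\ell$, for every large $\ell$.
\end{lemma}

\begin{proof}
Evaluate the Taylor term $Y_p$ on Fourier modes with wave numbers $j_1,\dots,j_p$. By symmetry we may assume that $|j_1|$ is the largest, and regard this mode as the argument of $dY$. The result is a mode of wave number at most $p|j_1|$ and size at most $C^p\prod_{i\ge2}|j_i|^\nu$. Young's inequality gives $\|Y_p(W)\|_\ell\le p^{\ell+1}C^p\|W\|_\ell\|W\|_{\nu+1}^{p-1}$.
\end{proof}

The next fact is known, see e.g. \cite{BBHM}. We include a proof of the holomorphic version that we need.

\begin{lemma}{\bf (Dirichlet-Neumann operator)}\label{lem:DN}
$G(\eta)\equiv|D|$.
\end{lemma}

\begin{proof}
Let $\eta,\psi$ be real and smooth. Let $\Theta$ be the harmonic conjugate of $\Phi$ vanishing on the bottom, and $\theta$ its trace on the surface, so that $G(\eta)\psi=-\theta_x$. By reflection, $\Phi+\ii\Theta$ is holomorphic between the curves $z(x):=x+\ii\eta(x)$ and $z^*(x):=x-\ii\eta(x)-2\ii h$. Its boundary values are $F:=\psi+\ii\theta$ and $\overline F$. The periodic Cauchy formula gives
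\[
2\pi\ii F(x)=\int_\T\cot\tfrac{z^*(x')-z(x)}2\,\overline F(x')\,dz^*(x')-{\rm p.v.}\!\int_\T\cot\tfrac{z(x')-z(x)}2\,F(x')\,dz(x')\,.
\]
The first kernel is smooth. The second differs from $\cot\frac{x'-x}2$ by
\[
2\,\pa_{x'}\log\Big(\cosh\tfrac\delta2+\ii\cot\tfrac{x'-x}2\,\sinh\tfrac\delta2\Big)\,,\qquad\delta:=\eta(x')-\eta(x)\,,
\]
which is smooth as well. The real and imaginary parts of these smooth kernels extend holomorphically in $\eta$. Taking the imaginary part of $F$ we get
\[
\theta=-\mathcal H\psi+S_1(\eta)\psi+S_2(\eta)\theta\,,\qquad\mathcal H:=-\ii\,\sgn D\,,
\]
with $S_1,S_2$ smoothing and $S_2(0)=-e^{-2h|D|}$. A Neumann series inverts $I-S_2(\eta)$ for small $\eta$. Hence $G(\eta)\equiv\pa_x\mathcal H=|D|$.
\end{proof}

We use the paraproduct $T_fg:=\sum_{|k|\le|j|/4}f_kg_je^{\ii(k+j)x}$. It preserves zero averages, $T_1=I$, and $\|T_fg\|_\ell\lesssim\|f\|_1\|g\|_\ell$. If $f$ is regular, the operators $T_f-f$ and $g\mapsto T_gf$ are smoothing, because in both of them the wave number of $f$ dominates that of the argument. Hence, for regular $f,g$ whose differentials have finite order,
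\be\label{dT}
d(T_fg)\equiv f\,dg\,.
\ee

\noindent{\bf Indices and symbols.} An \emph{index} is a pair $J=(j,\s)$ with $j\in\Z\setminus\{0\}$ and $\s=\pm$. For a tuple $\bK=((k_i,\tau_i))_i$ of indices we set
\[
\Sigma\bK:=\sum k_i\,,\quad|\bK|:=1+\sum|k_i|\,,\quad[\bK]:=\prod|k_i|\,,\quad\phi(\bK):=\sum\tau_i\Om_{k_i}\,.
\]
We call $\phi$ the \emph{phase}. The moduli of the wave numbers of a tuple, in decreasing order, are denoted by $\mu_1\ge\mu_2\ge\dots$, with $\mu_3:=1$ for pairs.

\begin{definition}{\bf (Symbols)}
A function $g(j,\bK)$, defined for $|j|\ge4|\bK|$, is a \emph{symbol of order $d$ with remainder of order $d'$} if
\[
g=\sum_{l\ge0,\ d-l/2>d'}g_l(\sgn j,\bK)\,|j|^{d-l/2}+O\big(|j|^{d'}|\bK|^\nu\big)\,,\qquad|g_l|\lesssim|\bK|^\nu\,.
\]
We call $g_0$ the \emph{principal coefficient}. The symbol is \emph{even} if $g_0$ does not depend on $\sgn j$.
\end{definition}

The difference $d-d'$ will always be bounded by an absolute constant. By Taylor's formula, symbols are stable under products and under shifts of $j$ by sums of the $k_i$.

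\begin{remark}\label{rem:far}
If $|g|\lesssim|j|^{d+\nu}$, it suffices to check the remainder estimate for $|\bK|\le c|j|^{1/10}$. Elsewhere $|j|\lesssim|\bK|^{10}$, and the estimate holds with a larger $\nu$.
\end{remark}

\section{The equations in complex good unknowns}

By Lemma \ref{lem:DN}, $X$, $B$ and $V$ are regular. So are the Taylor coefficient $a:=1+dB[X]+VB_x$ and $\beta:=a^{1/4}$. The shape derivative formula \cite[Chapter 3]{La}
\be\label{shape}
d\big(G(\eta)\psi\big)[\eta',\psi']=G(\eta)(\psi'-B\eta')-\pa_x(V\eta')
\ee
shows that their differentials have finite order. Let $\Lambda:=\Om(D)^{1/2}$, extended by $1$ on constants, and define
\[
\omega:=\psi-T_B\eta\,,\qquad u^\pm:=\tfrac1{\sqrt2}\big(\Lambda^{-1}T_\beta\eta\pm\ii\Lambda T_{1/\beta}\,\omega\big)\,,\qquad r:=s+\tfrac34\,.
\]
We write $u=(u^+,u^-)$ and $u_J:=(u^\s)_j$. By \eqref{dT} the map $W\mapsto(T_\beta\eta,T_{1/\beta}\omega)$ has a differential of order $0$, equal to the identity at $W=0$. By Lemma \ref{lem:tame} it is locally biholomorphic in $H^\ell$ for all large $\ell$. Thus $W$ is a regular function of $u$.

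\begin{lemma}{\bf (Equivalence of norms)}\label{lem:norm}
If $W\in X^s$ and $\|W\|_s$ is small, then $\|u\|_r\sim\|W\|_{X^s}$ and $\|u\|_{r-1}\lesssim\|W\|_s$.
\end{lemma}

\begin{proof}
The operators $T_\beta$ and $T_{1/\beta}$ are close to the identity. This gives the second claim, and also $\|u\|_r\sim\|\eta\|_{s+1/2}+\|\omega\|_{s+1}$. Use $\psi_x=V+B\eta_x$ and $B=G(\eta)\psi+V\eta_x$, together with \eqref{dT} and \eqref{shape}. We find
\[
d\big(V+T_{\eta_x}B-\omega_x\big)\equiv B_x\,d\eta\,,\qquad d\big(B-T_{\eta_x}V-G(0)\omega\big)\equiv-V_x\,d\eta\,.
\]
Both maps vanish to second order at $0$, so they are $O(\|W\|_s^2)$ in $H^s$ by Lemma \ref{lem:tame}. Since $T_{\eta_x}$ is small, $\|V\|_s+\|B\|_s$ and $\|\omega\|_{s+1}$ control each other up to $O(\|W\|_s^2)$. Finally $\psi=\omega+T_B\eta$.
\end{proof}

In the variable $u$, system \eqref{WW} reads $\pa_tu=\cX(u)=\sum_{p\ge1}\cX_p(u)$, where
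\[
(\cX_p(u))_{J}=\sum_{j_1+\dots+j_p=j}x_p(J;J_1,\dots,J_p)\,u_{J_1}\cdots u_{J_p}
\]
with $x_p$ symmetric in $J_1,\dots,J_p$, and $(\cX_1(u))_J=-\ii\s\Om_ju_J$. Let $V(\bK)$ and $\gamma(\bK)$ be the symmetric Taylor coefficients, in the variable $u$, of the functions $V$ and $\sqrt a$.

\begin{proposition}{\bf (Structure of the coefficients)}\label{prop:x}
For $p\ge2$, $J=(j,\s)$ and $J''=(j+\Sigma\bK,\s'')$ we have
\be\label{xp}
p\,x_p(J'';J,\bK)=-\ii\,\delta_{\s\s''}\big(jV(\bK)+\s|j|^{\frac12}\gamma(\bK)\big)+y_p(J'';J,\bK)\,,
\ee
with $|V(\bK)|+|\gamma(\bK)|+|y_p|\le C^p[\bK]^\nu$. For fixed $p,\s,\s''$, the function $y_p$ is an even symbol of order $0$ with remainder of order $-6$.
\end{proposition}

\begin{proof}
By \eqref{shape}, the linearization of \eqref{WW} in the unknowns $\eta'$ and $\omega':=\psi'-B\eta'$ is
\[
\pa_t\eta'=G(\eta)\omega'-\pa_x(V\eta')\,,\qquad\pa_t\omega'=-V\pa_x\omega'-a\eta'\,.
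\]
By \eqref{dT}, the differential of $u^\pm$ is $(v\pm\ii w)/\sqrt2$ modulo smoothing operators, where $v:=\Lambda^{-1}\beta\eta'$ and $w:=\Lambda\beta^{-1}\omega'$. Smoothing operators remain so when differentiated along $X$ or composed with operators of finite order. Since $G(\eta)\equiv\Lambda^4$, the operator $d\cX$, written in the components $(v,w)$, is therefore
\[
d\cX\equiv\begin{pmatrix}\Lambda^{-1}\big(\beta_t\beta^{-1}-\beta\pa_xV\beta^{-1}\big)\Lambda&\Lambda^{-1}\beta\Lambda^4\beta\Lambda^{-1}\\[1mm]-\Lambda\beta^2\Lambda&-\Lambda\big(\beta_t\beta^{-1}+\beta^{-1}V\pa_x\beta\big)\Lambda^{-1}\end{pmatrix}.
\]
Here $\beta_t:=d\beta[X]$, and all products are compositions of operators. The off-diagonal entries are $\pm\sqrt a\,|D|^{1/2}$ plus operators of order $-1/2$. Each diagonal entry is $-V\pa_x$, plus multiplication by a regular function, plus an operator of order $-1$. In the components $u^\pm$ this gives
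\[
d\cX=-V\pa_x-\ii\,{\rm diag}(1,-1)\sqrt a\,|D|^{\frac12}+\mathbf c+(\text{order }-\tfrac12)\,,
\]
where $\mathbf c$ is a matrix of regular functions.

The left hand side of \eqref{xp} is a matrix element of the Taylor term of degree $p-1$ of $d\cX$. The Cauchy estimates in $\mathcal L(L^2)$ thus give \eqref{xp} and the bounds. For fixed $p$, the smoothing part contributes $O(|j|^{-6}|\bK|^\nu)$. The explicit matrix contributes finitely many products of three kinds of factors: functions of $\bK$ of polynomial growth, powers of $\Lambda(j+\kappa)$, and $j+\kappa$, where the $\kappa$ are partial sums of the $k_i$. Since $\Lambda(j)=|j|^{1/4}(1+O(e^{-2h_0|j|}))$, the function $y_p$ is a symbol. Its principal coefficient is a Taylor coefficient of $\mathbf c$, so it is even.
\end{proof}

\noindent{\bf Reversibility.} Under $\psi\mapsto-\psi$, the functions $B,V,\omega$ are odd and $a$ is even. This involution therefore acts by $\mathcal R(u^+,u^-):=(u^-,u^+)$, and
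\be\label{rev}
\cX_p\circ\mathcal R=-\mathcal R\cX_p\,.
\ee

\section{Multilinear forms and their Lie derivatives}

A \emph{form of degree $n$} is an expression $F(u)=\sum_{\Sigma\bJ=0}f(\bJ)\,u_{J_1}\cdots u_{J_n}$ with $f$ symmetric. It is \emph{polynomially bounded} if $|f|\lesssim\mu_1^{2r+\nu}$. We set $L_pF:=dF[\cX_p]$. In particular $L_1F$ has coefficients $-\ii\phi(\bJ)f(\bJ)$.

To describe interactions of two high modes with low modes, we write
\[
\bJ=(J,J',\bK)\,,\qquad J=(j,\s)\,,\quad J'=(j',\s')\,,\quad j'=-j-\Sigma\bK\,.
\]

\begin{definition}{\bf (Classes of forms)}
Let $1\le\rho\le6$. The class $\cS_\rho$ consists of the polynomially bounded forms such that, for each $\s,\s'$, the function $f(J,J',\bK)$ is a symbol of order $2r$ with remainder of order $2r-\rho$. The form is \emph{even} if this symbol is even for $\s'=-\s$. It belongs to $\cA_\rho$ if the principal coefficient vanishes for $\s'=\s$.
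\end{definition}

A form in $\cS_\rho$ satisfies $|f|\lesssim\mu_1^{2r}\mu_3^\nu$. Momentum conservation gives $\mu_1\le n\mu_2$. Hence, for $r\ge\nu+2$, the Cauchy-Schwarz and Young inequalities yield
\be\label{formbound}
|f|\le\mu_1^{2r}\prod_{i\ge3}\mu_i^\nu\quad\Longrightarrow\quad|F(u)|\le C^n\|u\|_r^2\|u\|_{r-1}^{n-2}\,.
\ee

\begin{lemma}{\bf (Lie derivatives)}\label{lem:Lie}
Let $F\in\cA_\rho$ have degree $n\ge2$, and let $r$ be large.

$(i)$ If $\rho\ge2$ and $p\ge2$, then $L_pF\in\cS_{\rho-1}$. It is even if $F$ is even.

$(ii)$ For all $p\ge1$, we have $|L_pF(u)|\le C^p\|u\|_r^2\|u\|_{r-1}^{n+p-3}$.

$(iii)$ Along a solution with $\|W\|_s$ small,
\[
F(u(T))-F(u(0))=\int_0^T\sum_{p\ge1}L_pF(u(t))\,dt\,.
\]
\end{lemma}

\begin{proof}
Let $p\ge2$. The coefficient of $L_pF$ at a tuple $\bJ$ is $n$ times the average, over the splittings of $\bJ$ into a $p$-tuple $\bJ_1$ and its complement $\bJ_2$, of
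\[
\sum_{\s''=\pm}f(J'',\bJ_2)\,x_p(J'';\bJ_1)\,,\qquad J''=(\Sigma\bJ_1,\s'')\,.
\]
By \eqref{xp} it is at most $C^p\mu_1^{2r+\nu}\prod_{i\ge3}\mu_i^\nu$. Write $\bJ=(J,J',\bK)$, where $J,J'$ have the two largest wave numbers. If $|j|<8|\bK|$, this bound is already at most $C^p\mu_1^{2r}[\bK]^\nu$ for a larger $\nu$. So we assume $|j|\ge8|\bK|$, and distinguish three types of splitting.

\emph{Both $J,J'$ lie in $\bJ_2$.} Then $x_p$ depends only on $\bK$. The term inherits the expansion of $f$, and its evenness.

\emph{Both $J,J'$ lie in $\bJ_1$.} Then $|f|\lesssim|\bK|^{2r+\nu}$ and $|x_p|\le C^p|j|^{1+\nu}[\bK]^\nu$. If $2r\ge\nu+7$, the product is at most $C^p|j|^{2r-6}|\bK|^{2\nu+7}[\bK]^\nu$, which is a remainder.

\emph{The indices $J,J'$ are separated.} Pair the splitting $\bJ_1=(J,\bK_1)$, $\bJ_2=(J',\bK_2)$ with the one in which $J$ and $J'$ are exchanged. Put
\[
\kappa:=\Sigma\bK_1\,,\qquad g(l):=f\big((l,\s),(-l-\Sigma\bK_2,\s'),\bK_2\big)\,.
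\]
Up to the factor $-\ii/p$, the two explicit terms of \eqref{xp} contribute
\begin{align}
&V(\bK_1)\Big(j\big(g(j+\kappa)-g(j)\big)-(\Sigma\bK)\,g(j)\Big)\,,\label{tr}\\
&\gamma(\bK_1)\Big(\s|j|^{\frac12}g(j+\kappa)+\s'|j'|^{\frac12}g(j)\Big)\,.\label{di}
\end{align}
The term \eqref{tr} is a symbol of order $2r$ with remainder of order $2r-\rho+1$. Its principal coefficient is $V(\bK_1)(2r\kappa-\Sigma\bK)g_0$. If $\s'=-\s$, the leading terms in \eqref{di} cancel and \eqref{di} has order $2r-\frac12$. If $\s'=\s$, then $g_0=0$ and \eqref{di} has order $2r$. Finally, the terms containing $y_p$ have order $2r$. For $\s'=-\s$ their principal coefficients are products of those of $y_p$ and $f$, hence independent of $\sgn j$ when $F$ is even. With Remark \ref{rem:far}, this proves $(i)$.

The same computation bounds the coefficient by $C^p\mu_1^{2r}[\bK]^\nu$, and \eqref{formbound} gives $(ii)$. Besides polynomial boundedness, this bound uses only the estimates
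\be\label{used}
\begin{gathered}
|g(j)|\lesssim|j|^{2r}|\bK|^\nu\,,\qquad|g(j+\kappa)-g(j)|\lesssim|j|^{2r-1}|\bK|^\nu\,,\\
|g(j)|\lesssim|j|^{2r-\frac12}|\bK|^\nu\quad\text{if }\s'=\s\,.
\end{gathered}
\ee
For $p=1$ we use instead that $|\phi|\lesssim|\bK|$ if $\s'=-\s$, and $|\phi|\lesssim|j|^{1/2}$ if $\s'=\s$.

To prove $(iii)$, multiply $f$ by $\prod_i\vartheta(j_i/R)$, where $\vartheta\in C_c^\infty(\R)$ equals $1$ near $0$. The resulting form is a polynomial in finitely many modes, for which $(iii)$ is the chain rule. It satisfies \eqref{used} uniformly in $R\geq1$. Since $u$ is bounded in $H^r$ and small in $H^{r-1}$, we may let $R\to\infty$ by dominated convergence.
\end{proof}

\section{Three and four waves interactions}

For $\xi\ge1$ we have $\Om(\xi)\sim\xi^{1/2}$. Also $\Om'/\Om=\frac1{2\xi}\big(1+\frac{2h\xi}{\sinh2h\xi}\big)$, so $\Om'(\xi)\sim\xi^{-1/2}$. Moreover
\be\label{en}
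e_n:=\sqrt n-\Om_n=\sqrt n\,e^{-2hn}\big(1+O(e^{-2hn})\big)>0\,.
\ee

\begin{lemma}{\bf ($3$-waves interactions)}\label{lem:3}
For $1\le m\le n$,
\be\label{sub}
\Om_m+\Om_n-\Om_{m+n}\ge c\sqrt m\,.
\ee
Consequently $|\phi(\bJ)|\ge c$ for every triple with $\Sigma\bJ=0$.
\end{lemma}

\begin{proof}
The function $\Om(\xi)/\xi$ decreases. So the left hand side of \eqref{sub} is at least
\[
\Om_m-\tfrac12\Om_{2m}=\Om_m\big(1-(1+\tanh^2(hm))^{-1/2}\big)\ge c\sqrt m\,.
\]
The moduli of a triple with zero momentum are $m,n,m+n$. For the choices of signs not covered by \eqref{sub}, we have $|\phi|\ge\Om_m$.
\end{proof}

A \emph{quartet} is a $4$-tuple with $\Sigma\bJ=0$. It is \emph{trivial} if it splits into two pairs, each with equal $|j|$ and opposite signs $\s$. We set $\phi^\infty(\bJ):=\sum\s_i\sqrt{|j_i|}$.

\begin{lemma}{\bf ($4$-waves interactions)}\label{lem:4}
There is $M=M(h_0)$ such that every non-trivial quartet with $\mu_1>M$ satisfies one of the following:

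$(a)$ $|\phi|\ge\mu_1^{-8}$;

$(b)$ $\phi^\infty=0$, all the sums $j_i+j_l$ with $i\ne l$ have modulus at least $\mu_4$, and $|\phi|\ge c\,e^{-2h\mu_4}$.
\end{lemma}

\begin{proof}
Label the moduli as $n_1\le n_2\le n_3\le n_4$ and assume $\s_4=+$. Momentum conservation gives $n_4\le n_1+n_2+n_3$. Suppose that $n_4$ is large and that $(a)$ fails.

If at most one sign is negative, then $\phi\ge\Om_{n_1}$. If three are negative, then $\phi\le-c$ by \eqref{sub}. If two are negative and $\s_1=-$, then $\phi$ is a sum of two non-negative differences of frequencies. They do not both vanish, so $\phi\gtrsim n_4^{-1/2}$. These cases are thus excluded, and
\[
\phi=(\Om_{n_4}-\Om_{n_3})-(\Om_{n_2}-\Om_{n_1})\,.
\]
We have $n_1<n_2$, since otherwise again $\phi\gtrsim n_4^{-1/2}$.

\emph{Step 1: all four wave numbers are large.} By \eqref{sub},
\[
\phi\le2\Om_{n_1}+\Om_{n_2+n_3}-\Om_{n_2}-\Om_{n_3}\le2\sqrt{n_1}-c\sqrt{n_2}\,.
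\]
As $|\phi|\le1$, we get $n_1\gtrsim n_2$. Next, $n_4-n_3\le2n_2$ and $n_3\ge n_4/3$, so
\[
n_2^{-1/2}\lesssim\Om_{n_2}-\Om_{n_1}\le\Om_{n_4}-\Om_{n_3}+|\phi|\lesssim n_2\,n_4^{-1/2}\,.
\]
Hence $n_1\gtrsim n_2\gtrsim n_4^{1/3}$.

\emph{Step 2: $\phi^\infty=0$.} By Step 1 and \eqref{en}, $|\phi^\infty|\le2n_4^{-8}$. Now $\phi^\infty$ is an algebraic integer of degree at most $16$, whose conjugates are bounded by $4\sqrt{n_4}$. If it were not zero, its norm would give $|\phi^\infty|\ge(4\sqrt{n_4})^{-15}$. This is impossible for large $n_4$.

\emph{Step 3: the shape of the quartet.} Since $n_1<n_2$, the condition $\Sigma\bJ=0$ reads $n_4=n_2+n_3\pm n_1$. With the minus sign, the pairs $\{\sqrt{n_1},\sqrt{n_4}\}$ and $\{\sqrt{n_2},\sqrt{n_3}\}$ would have equal sums and equal sums of squares. They would coincide, contrary to $n_1<n_2$. Hence $j_1,j_2,j_3$ have the same sign, and every $j_i+j_l$ has modulus at least $2n_1$. Squaring $\sqrt{n_4}=\sqrt{n_2}+\sqrt{n_3}-\sqrt{n_1}$ gives
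\[
n_1^{-1/2}=n_2^{-1/2}+n_3^{-1/2}\,,\qquad\text{whence}\quad n_3\ge4n_1\,.
\]

\emph{Step 4: the lower bound.} We have $\phi=e_{n_2}+e_{n_3}-e_{n_1}-e_{n_4}$. By \eqref{en}, as $n_1\to\infty$,
\[
e_n/e_{n_1}\le(1+o(1))\,e^{-h_0(n-n_1)}\qquad\text{uniformly for }n>n_1\,.
\]
Therefore $e_{n_2}+e_{n_3}\le(e^{-h_0}+o(1))\,e_{n_1}$, and $-\phi\ge c\,e_{n_1}\ge c\,e^{-2hn_1}$.
\end{proof}

\begin{remark}\label{rem:res}
Both difficulties mentioned in the introduction do occur. For $n\ge5$, the phase $\Om_1+\Om_{2n+1}-2\Om_n$ is positive for small $h$ and negative for large $h$, so it vanishes at some depth. At every finite depth, $\Om_q+\Om_{9q}-2\Om_{4q}$ is asymptotic to $-\sqrt q\,e^{-2hq}$ as $q\to\infty$.
\end{remark}

\section{Modified energy and cubic life span}

With $M$ as in Lemma \ref{lem:4}, define
\be\label{weight}
N(u):=\sum_jm_j\,u_{(j,+)}u_{(-j,-)}\,,\qquad m_j:=\begin{cases}\Om_j&\text{if }|j|\le M\,,\\|j|^{2r}&\text{if }|j|>M\,.\end{cases}
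\ee
For real $W$ we have $N(u)\sim\|u\|_r^2$. The form $N$ is even, belongs to $\cA_6$, and satisfies $L_1N=0$.

We shall divide by phases. Let $|\bK|\le c|j|^{1/10}$. If $\s'=\s$, then $\phi(J,J',\bK)=2\s|j|^{1/2}+O(|\bK|)$. If $\s'=-\s$, then
\be\label{phase}
\phi(J,J',\bK)=\phi(\bK)-\tfrac12\s\,(\sgn j)(\Sigma\bK)\,|j|^{-\frac12}+\dots\,,
\ee
where the dots denote a symbol of order $-3/2$. Expanding a geometric series, we see that in this region $1/\phi$ is a symbol, with remainder of any fixed order,
\begin{itemize}
\item[(D1)] of order $-1/2$, if $\s'=\s$;
\item[(D2)] of order $0$ and even, if $\s'=-\s$ and $|\phi(\bK)|\gtrsim|\bK|^{-1/2}$;
\item[(D3)] of order $1/2$, if $\s'=-\s$, $\phi(\bK)=0$ and $\Sigma\bK\ne0$.
\end{itemize}

By Lemma \ref{lem:Lie}, $C_3:=L_2N$ is an even form in $\cS_5$. Let $F_3$ have coefficients $f_3:=c_3/(\ii\phi)$, so that
\be\label{hom3}
L_1F_3+C_3=0\,.
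\ee
It is polynomially bounded by Lemma \ref{lem:3}. By (D1), (D2) and Remark \ref{rem:far}, it is an even form in $\cA_5$. Consequently
\[
C_4:=L_3N+L_2F_3\quad\text{is an even form in }\cS_4\,.
\]

\subsection{Normal form identification}

We first recall the formal Birkhoff normal form. In the canonical variables $z^\pm:=(\Lambda^{-1}\eta\pm\ii\Lambda\psi)/\sqrt2$, expand $H=H_2+H_3+H_4+\dots$. With $G_0:=G(0)$, one has \cite{CrSu}
\[
H_3=\frac12\int_\T\eta\big(\psi_x^2-(G_0\psi)^2\big)\,,\qquad H_4=\frac12\int_\T\big((\eta G_0\psi)\,G_0(\eta G_0\psi)+\eta^2\psi_{xx}G_0\psi\big)\,.
\]
We normalize the Poisson bracket so that $\{F,H\}$ is the derivative of $F$ along $X$. By Lemma \ref{lem:3} there is a unique cubic form $\chi$ with $\{H_2,\chi\}=-H_3$, and its coefficients are $O(\mu_1^\nu)$. Writing ${\rm ad}:=\{\cdot,\chi\}$, we have, as formal series,
\[
e^{\rm ad}H=H_2+Z+\dots\,,\qquad Z:=H_4+\tfrac12\{H_3,\chi\}\,.
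\]
The coefficients $Z(\bJ)$ are $O(\mu_1^\nu)$. The same formulas with $h=\infty$ define $Z^\infty$. We use the following result.

\begin{theorem}{\bf (\cite{DZ,CW}; see also \cite[Section 1]{BFP})}\label{thm:DZ}
If $\bJ$ is a non-trivial quartet with $\phi^\infty(\bJ)=0$, then $Z^\infty(\bJ)=0$.
\end{theorem}

\begin{lemma}\label{lem:Z}
In case $(b)$ of Lemma \ref{lem:4}, $|Z(\bJ)|\lesssim\mu_1^\nu e^{-2h\mu_4}\lesssim\mu_1^\nu|\phi(\bJ)|$.
\end{lemma}

\begin{proof}
The coefficient $Z(\bJ)$ is a sum of boundedly many terms, given by the same formulas for all $h\le\infty$. Each term is a product of a polynomial in the $j_i$, powers of $\Om_n^{\pm1/2}$, and at most one inverse of a $3$-waves phase. The wave numbers $n$ which occur, also in that phase, are the $j_i$ and the sums $j_i+j_l$. In case $(b)$ they all have modulus at least $\mu_4$. By \eqref{en}, each $\Om_n$ is then $\sqrt{|n|}\,(1+O(e^{-2h\mu_4}))$. The $3$-waves phases are bounded below by Lemma \ref{lem:3}. Therefore $|Z(\bJ)-Z^\infty(\bJ)|\lesssim\mu_1^\nu e^{-2h\mu_4}$, and Theorem \ref{thm:DZ} applies.
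\end{proof}

\begin{proposition}{\bf (The quartic term is divisible by the phase)}\label{prop:id}
For every quartet, the coefficient of $C_4$ satisfies $|c_4(\bJ)|\lesssim\mu_1^{2r+\nu}|\phi(\bJ)|$.
\end{proposition}

\begin{proof}
Consider the formal series $\widetilde N:=e^{-{\rm ad}}N(z)$. Since $\{N,H_2\}=0$,
\[
\{\widetilde N,H\}=e^{-{\rm ad}}\{N,e^{\rm ad}H\}=\{N,Z\}+(\text{degree}\ge5)\,.
\]
The variable $z$ is a regular function of $u$, tangent to the identity, so its Taylor coefficients are $O(\mu_1^\nu)$. Hence $\widetilde N=N(u)+\widetilde F_3(u)+\widetilde F_4(u)+\dots$, with $\widetilde F_3$ and $\widetilde F_4$ polynomially bounded. By momentum conservation, each coefficient here is a sum of boundedly many terms.

The derivative of $\widetilde N$ along the flow can be computed in either set of variables. In degree $3$ this gives $L_1\widetilde F_3+C_3=0$, so $\widetilde F_3=F_3$ by Lemma \ref{lem:3}. In degree $4$ it gives $L_1\widetilde F_4+C_4=\{N,Z\}$. That is, for a numerical constant $c_0$,
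\[
c_4(\bJ)=\ii\phi(\bJ)\widetilde f_4(\bJ)+c_0\Big(\sum_i\s_im_{j_i}\Big)Z(\bJ)\,.
\]
The first term satisfies the claimed bound. For the second there are four cases.
\begin{itemize}
\item On a trivial quartet, $\sum\s_im_{j_i}=0$.
\item If $\mu_1\le M$, then $\sum\s_im_{j_i}=\phi(\bJ)$ by \eqref{weight}.
\item In case $(a)$ of Lemma \ref{lem:4}, $1\le\mu_1^8|\phi(\bJ)|$.
\item In case $(b)$, we apply Lemma \ref{lem:Z}.\qedhere
\end{itemize}
\end{proof}

Define $F_4$ by $f_4:=c_4/(\ii\phi)$ if $\phi\ne0$, and $f_4:=0$ otherwise. By Proposition \ref{prop:id}, it is polynomially bounded and
\be\label{hom4}
L_1F_4+C_4=0\,.
\ee

\begin{lemma}\label{lem:F4}
$F_4\in\cA_3$.
\end{lemma}

\begin{proof}
By Remark \ref{rem:far} we may assume $|\bK|\le c|j|^{1/10}$. If $\s'=\s$ we use (D1). Let $\s'=-\s$. As $\bK$ has two indices, either $|\phi(\bK)|\gtrsim|\bK|^{-1/2}$, and we use (D2), or $\bK=((k,+),(\pm k,-))$ up to order. With the minus sign the quartet is trivial and $f_4=0$.

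There remains $\bK=((k,+),(k,-))$. Here (D3) loses half a derivative, so we must show that the principal coefficient of $c_4$ vanishes. Since $N\circ\mathcal R=N$, identity \eqref{rev} gives in turn
\[
C_3\circ\mathcal R=-C_3\,,\qquad F_3\circ\mathcal R=F_3\,,\qquad C_4\circ\mathcal R=-C_4\,.
\]
So $c_4$ changes sign when all the $\s_i$ are reversed. This operation only permutes the indices of $\bK$. By the symmetry of $c_4$,
\[
c_4\big((j,+),(j',-),\bK\big)=-c_4\big((j',+),(j,-),\bK\big)\,,\qquad j'=-j-2k\,.
\]
Letting $|j|\to\infty$, we see that the principal coefficient is odd in $\sgn j$. But $C_4$ is even, so this coefficient is zero. Thus $f_4$ is a symbol of order $2r$ with remainder of order $2r-\frac72$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:E} and \ref{thm:main}}

\begin{proof}[{\bf Proof of Theorem \ref{thm:E}}]
The exponent $\nu$ has been increased finitely many times, independently of $s$. We fix $s_0$ large compared to its final value, and set
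\[
\cE:={\rm Re}\,(N+F_3+F_4)\,.
\]
By \eqref{formbound} and Lemma \ref{lem:norm}, $\cE\sim\|W\|_{X^s}^2$ when $\|W\|_s$ is small. By Lemma \ref{lem:Lie}$(iii)$, \eqref{hom3} and \eqref{hom4},
\be\label{dE}
\frac{d\cE}{dt}={\rm Re}\Big(\sum_{p\ge4}L_pN+\sum_{p\ge3}L_pF_3+\sum_{p\ge2}L_pF_4\Big)
\ee
in the integrated sense. By Lemma \ref{lem:Lie}$(ii)$, the right hand side is $O(\|u\|_{r-1}^3\|u\|_r^2)$. Lemma \ref{lem:norm} now gives \eqref{quintic}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
By reversibility we consider $t\ge0$. The norm $\|W(t)\|_s$ is continuous in $t$. Suppose that it is at most $A\e\le\bar\e$ on $[0,T]$. Theorem \ref{thm:E} and Gronwall's inequality give
\[
\|W(t)\|_{X^s}\le C_1\e\exp(C_1A^3\e^3t)\,,\qquad t\in[0,T]\,,
\]
with $C_1\geq1$ independent of $A$. Take $A:=4C_1$, and $c$ so small that the exponential is at most $2$ for $t\le c\e^{-3}$. Then $\|W\|_s\le\|W\|_{X^s}\le A\e/2$, which improves the assumption. The local theory and a continuity argument extend the solution to $[0,c\e^{-3}]$, with the bound \eqref{bound}.
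\end{proof}

\section{Generic depths}\label{sec:gen}

We now remove the part of the quintic term in \eqref{dE} which contains three low modes. For an integer $L\ge2$, let $\mathcal T_L$ be the set of all triples with $\mu_1\le L$, with no condition on the momentum. Let $\mathcal Q_L$ be the set of $5$-tuples with $\Sigma\bJ=0$ and $\mu_3\le L$. Put
\[
\delta_L(h):=\min\Big\{1,\ \inf_{\mathcal T_L\cup\mathcal Q_L}|\phi|\Big\}\,.
\]

\begin{lemma}{\bf (Non-resonance conditions)}\label{lem:delta}
For $h$ outside a countable set, $\delta_L>0$ for all $L$. For almost every $h$, $\delta_L\ge\exp(-L^3)$ for all large $L$.
\end{lemma}

\begin{proof}
Set $\lambda:=e^{-2h}$. Then
\[
\Om_n=\sqrt n\,\Big(\frac{1-\lambda^n}{1+\lambda^n}\Big)^{1/2}=\sqrt n\,\big(1-\lambda^n+O(\lambda^{2n})\big)
\]
is holomorphic in the unit disc. For a tuple in $\mathcal T_L\cup\mathcal Q_L$, write $\phi=\sum_{n\ge1}b_n\Om_n$ with integers $b_n$.

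We claim that $b_n\ne0$ for some $n\le4L$. If $\mu_1\le4L$, this holds because the tuple has odd length. Otherwise it is a $5$-tuple with $\mu_2>L$, and we apply the same remark to its three lowest indices. If $n$ is the least integer with $b_n\ne0$, the coefficient of $\lambda^n$ in $\phi$ is $-b_n\sqrt n$, of modulus at least $1$. In particular $\phi$ has at most countably many zeros.

Let $(J,J',\bK)\in\mathcal Q_L$, with $\bK\in\mathcal T_L$ and $|j|$ large compared to $L^2$. Then
\be\label{tail}
|\phi|\ge1\ \text{ if }\s'=\s\,,\qquad|\phi-\phi(\bK)|\lesssim L|j|^{-1/2}\ \text{ if }\s'=-\s\,.
\ee
Only finitely many elements of $\mathcal Q_L$ have bounded $|j|$, so the first assertion follows.

Fix $0<\lambda_1<\lambda_2<1$. On the disc $|\lambda|\le\lambda_2$ we have $|\phi(\lambda)-\phi(0)|\le A$, with $A$ independent of the tuple. If $|\phi(0)|>A+1$, then $|\phi|>1$ on this disc. Otherwise $|\phi|\le2A+1$ there, while $\max_{|\lambda|\le\lambda_1}|\phi|\ge\lambda_1^{4L}$ by the Cauchy estimates. Jensen's formula then shows that $\phi$ has at most $CL$ zeros in an intermediate disc. Let $P$ be the monic polynomial with these zeros. Harnack's inequality gives $|\phi/P|\ge e^{-CL}$ for $|\lambda|\le\lambda_1$. By Cartan's lemma \cite[Lecture 11]{Le} applied to $P$, in both cases
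\[
{\rm meas}\{\lambda\in(0,\lambda_1):|\phi(\lambda)|\le\delta\}\le C\delta^{c/L}\,,\qquad0<\delta<1\,.
\]
Apply this with $\delta=\exp(-L^{3/2})$ to the $O(L^3)$ elements of $\mathcal T_L$. Apply it with $\delta=\exp(-L^3)$ to the $O(L^3\exp(3L^{3/2}))$ elements of $\mathcal Q_L$ with $\mu_1\le\exp(3L^{3/2})$. The excluded measures are summable in $L$. By the Borel-Cantelli lemma, for almost every $\lambda<\lambda_1$ all these lower bounds hold when $L$ is large. For the other elements of $\mathcal Q_L$, \eqref{tail} then gives $|\phi|\ge\frac12\exp(-L^{3/2})$. Since $\lambda_1<1$ is arbitrary, the lemma is proved.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:gen}}]
The quintic part of \eqref{dE} is the real part of
\[
C_5:=L_4N+L_3F_3+L_2F_4\,,
\]
which belongs to $\cS_2$ by Lemmata \ref{lem:Lie} and \ref{lem:F4}. Split $C_5=C_5^{\le}+C_5^{>}$ according to whether $\mu_3\le L$ or $\mu_3>L$. Since $|c_5|\lesssim\mu_1^{2r}\mu_3^\nu$, the proof of \eqref{formbound} gives
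\[
|C_5^>(u)|\lesssim L^{-(r-\nu-2)}\|u\|_r^2\|u\|_{r-1}^3\,.
\]

Assume $\delta_L>0$, and let $F_5$ have coefficients $c_5^\le/(\ii\phi)$. We claim that $\delta_L^3F_5\in\cA_1$, uniformly in $L$. It is polynomially bounded. For $|j|\ge4|\bK|$ the condition $\mu_3\le L$ involves only $\bK$. Write $\phi=\phi_0+\phi_1$, where $\phi_0:=\phi(\bK)$ if $\s'=-\s$, and $\phi_0:=2\s|j|^{1/2}$ if $\s'=\s$. Then
\[
\frac1\phi=\frac1{\phi_0}-\frac{\phi_1}{\phi_0^2}+\frac{\phi_1^2}{\phi_0^2\,\phi}\,,\qquad|\phi|,\,|\phi_0|\ge\delta_L\,.
\]
By \eqref{phase}, $\delta_L^3/\phi$ is a symbol of order $0$ if $\s'=-\s$. It is a symbol of order $-1/2$ if $\s'=\s$. In both cases the remainder has order $-1$, with bounds independent of $L$. This proves the claim.

Set $\cE_L:=\cE+{\rm Re}\,F_5$. Since $L_1F_5+C_5^\le=0$, Lemma \ref{lem:Lie} and \eqref{formbound} give, as long as $\|W\|_s\le A\e$,
\[
|\cE_L-\cE|\lesssim\delta_L^{-3}(A\e)^3\|W\|_{X^s}^2\,,\qquad\Big|\frac{d\cE_L}{dt}\Big|\lesssim(A\e)^3\big(L^{-(r-\nu-2)}+\delta_L^{-3}A\e\big)\|W\|_{X^s}^2\,.
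\]
If $\delta_L^{-3}\le\e^{-1/2}$, the bootstrap argument of Theorem \ref{thm:main} therefore yields \eqref{bound} with
\[
T_\e=c\,\e^{-3}\min\{L^{r-\nu-2},\e^{-1/2}\}\,,
\]
where $c$ and the constant in \eqref{bound} do not depend on $L$. For $(i)$, Lemma \ref{lem:delta} allows us to choose $L=L(\e)\to\infty$ with $\delta_L^{-3}\le\e^{-1/2}$. For $(ii)$, we take for $L$ the integer part of $(\frac16|\log\e|)^{1/3}$, and $s_0\ge\nu+2$. Then $r-\nu-2>s-s_0$, and $T_\e\ge\e^{-3}|\log\e|^{(s-s_0)/3}$ for small $\e$.
\end{proof}

\end{document}
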